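\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\newcommand{\Mk}{\mathcal M_\kappa}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bl}[1]{\mathfrak b^{\mathrm{loc}}_{#1}}
\newcommand{\dl}[1]{\mathfrak d^{\mathrm{loc}}_{#1}}
\newcommand{\LCU}{\mathsf{LCU}}
\newcommand{\COB}{\mathsf{COB}}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\on}{\mathord\upharpoonright}

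\title{Cicho\'n's maximum at an inaccessible cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From a supercompact cardinal $\kappa$ we obtain a model in which $\kappa$ is inaccessible and $\fb_\kappa<\non(\Mk)$. With three strongly compact cardinals above $\kappa$ we obtain
\[
\kappa^+=\bl0<\bl1<\fb_\kappa<\non(\Mk)<\cov(\Mk)<\fd_\kappa<\dl1<\dl0=2^\kappa,
\]
where the indices $0$ and $1$ refer to localization by slaloms of width $|\beta|$ and $2^{|\beta|}$. Any finite number of further widths can be added. This answers two questions of Brendle, Brooke-Taylor, Friedman and Montoya.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Dominating and avoiding}
Let $\kappa$ be (strongly) inaccessible. Is it easier to stay eventually different from a family of functions in $\kappa^\kappa$ than to dominate it?

The least size of a family that cannot be dominated is called $\fb_\kappa$. The least size of a family from which no function is eventually different is $\non(\Mk)$, the uniformity of the $\kappa$-meager ideal. Clearly $\fb_\kappa\le\non(\Mk)$, and we are asking whether the inequality can be strict.

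On $\omega$ it can: one iterates eventually different forcing with finite support, and a preservation theorem shows that no dominating real appears. At $\kappa$ the supports are infinite, and the preservation argument breaks down at limits of small cofinality.

\subsection*{The higher Cicho\'n diagram}
We write $\forall^*\beta$ for ``for all sufficiently large $\beta<\kappa$''. The following characteristics will be considered.
\begin{itemize}
\item The additivity, covering number, uniformity and cofinality of $\Mk$. This ideal consists of the unions of $\kappa$ many nowhere dense subsets of $2^\kappa$, in the topology generated by initial segments.
\item The unbounding and dominating numbers $\fb_\kappa$ and $\fd_\kappa$ of $(\kappa^\kappa,\le^*)$.
\item The localization cardinals. Set $h_0(\beta)=|\beta|+\aleph_0$ and $h_{m+1}(\beta)=2^{h_m(\beta)}$. An \emph{$m$-slalom} is a function $y$ on $\kappa$ with $y(\beta)\subseteq\kappa$ and $|y(\beta)|\le h_m(\beta)$. It \emph{captures} $f$ if $(\forall^*\beta)\,f(\beta)\in y(\beta)$. Then $\bl m$ is the least size of a family that no single $m$-slalom captures, and $\dl m$ is the least number of $m$-slaloms needed to capture all of $\kappa^\kappa$.
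\end{itemize}
Brendle, Brooke-Taylor, Friedman and Montoya~\cite{BBFM} established the following picture, in which arrows are ZFC inequalities:
\[
\xymatrix@=2.2ex{
&&&&\non(\Mk)\ar[r]&\cof(\Mk)\ar[r]&\cdots\ar[r]&\dl1\ar[r]&\dl0\ar[r]&2^\kappa\\
&&&&\fb_\kappa\ar[r]\ar[u]&\fd_\kappa\ar[u]\\
\kappa^+\ar[r]&\bl0\ar[r]&\bl1\ar[r]&\cdots\ar[r]&\add(\Mk)\ar[r]\ar[u]&\cov(\Mk)\ar[u]
}
\]

Much less is known about independence here than on $\omega$. Cummings and Shelah~\cite{CS} controlled $\fb_\kappa$, $\fd_\kappa$ and $2^\kappa$. Shelah~\cite{Sh} obtained $\cov(\Mk)<\fd_\kappa$ at a supercompact $\kappa$. The consistency of $\dl1<\dl0$ is proved in~\cite{BBFM}, and van der Vlugt~\cite{vdV} separated many localization cardinals on the right-hand side. For a higher null ideal, see~\cite{BGS}.

The corresponding problems on the left-hand side were asked in~\cite{BBFM} (see also~\cite{KLLS,vdV}), and to my knowledge they have remained open:
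\begin{quote}
Is $\fb_\kappa<\non(\Mk)$ consistent for an inaccessible $\kappa$?\\
Is $\bl0<\bl1$ consistent?
\end{quote}
We answer both positively. In fact, for each $n\ge1$ we get a model of
\begin{multline*}
\kappa^+=\bl0<\bl1<\dots<\bl n<\add(\Mk)=\fb_\kappa<\non(\Mk)<{}\\
<\cov(\Mk)<\fd_\kappa=\cof(\Mk)<\dl n<\dots<\dl1<\dl0=2^\kappa .
\end{multline*}
This is an analogue of Cicho\'n's maximum, which Goldstern, Kellner and Shelah~\cite{GKS} obtained on $\omega$.

\subsection*{Large cardinals}
The inequality $\bl0<\bl1$ needs only the inaccessibility of $\kappa$. To separate the whole left-hand side we start with a supercompact $\kappa$. For the right-hand side we use, in addition, $n+2$ strongly compact cardinals above $\kappa$. In the final models $\kappa$ is inaccessible; we do not claim that it is still supercompact.

\subsection*{Annotated contents}
The plan of the proof is that of~\cite{GKS}: construct a forcing for the left-hand side which has ``strong witnesses'', and then move the right-hand side by Boolean ultrapowers.

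Section~\ref{sec:initial} contains the initial forcing. As in~\cite{GMS,GKS}, each iterand sees only a set $w_\alpha$ of earlier steps, and $\fb_\kappa$ is kept small by ultrafilter limits of eventually different conditions. This requires $w_\alpha$ to be closed under such limits. On $\omega$ the ultrafilters are built along with the iteration. At $\kappa$ this is not available, since an increasing $\omega$-chain of $\kappa$-complete ultrafilters in successive extensions need not generate a $\kappa$-complete filter.

We therefore proceed in the opposite order. We first force with \emph{all} small sets $w_\alpha$, using many copies of each iterand. Then we obtain one normal ultrafilter from a master condition, and keep only the subalgebra generated by the steps that turn out to be good for it. The bad steps still occur in conditions, but permuting their copies moves them out of the root of a $\Delta$-system. The idea of passing to a subalgebra of a larger symmetric iteration comes from Shelah's corrected iterations~\cite{Sh}. Master conditions are used to produce ultrafilters in a related way in~\cite{DS,BFFM}.

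Section~\ref{sec:bup} recalls the embeddings of~\cite{GKS} and checks that they preserve strong witnesses at $\kappa$. According to~\cite{Br}, Boolean ultrapowers were applied to higher characteristics in unpublished work of Raghavan and Shelah on almost disjointness.

Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:q} lists some questions.

\section{The initial forcing}\label{sec:initial}

\subsection{Relations and strong witnesses}
Fix $n\ge1$ and set $N=n+2$.

\begin{definition}
For $f\in\kappa^\kappa$ we define:
\begin{itemize}
\item for $k\le n$: $f\mathrel{R_k}y$ if $y$ is a $k$-slalom and $(\forall^*\beta)\,f(\beta)\in y(\beta)$;
\item $f\mathrel{R_{n+1}}y$ if $y\in\kappa^\kappa$ and $(\forall^*\beta)\,f(\beta)\le y(\beta)$;
\item $f\mathrel{R_N}y$ if $y\in\kappa^\kappa$ and $(\forall^*\beta)\,f(\beta)\ne y(\beta)$.
\end{itemize}
In each case we say that $y$ \emph{bounds} $f$. Let $\fb(R_k)$ be the least size of a family without a common bound, and $\fd(R_k)$ the least size of a set containing a bound for every $f$.
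\end{definition}

For $k\le n+1$ these are, by definition, the cardinals $\bl k,\dl k$ and $\fb_\kappa,\fd_\kappa$. Trivially $\fb(R_0)\ge\kappa^+$ and $\fd(R_k)\le2^\kappa$.

\begin{fact}[\cite{La,BHZ}; see \cite{BBFM}]\label{fact:char}
For inaccessible $\kappa$ we have $\fb(R_N)=\non(\Mk)$ and $\fd(R_N)=\cov(\Mk)$. Also, $\add(\Mk)=\min(\fb_\kappa,\cov(\Mk))$ and $\cof(\Mk)=\max(\fd_\kappa,\non(\Mk))$.
\end{fact}

Call a forcing \emph{suitable} if it is $\kappa^+$-cc and adds no sequences of ordinals of length ${<}\kappa$. Such a forcing preserves all cofinalities, the set $V_\kappa$, and the functions $h_m$. The next two notions are taken from~\cite{GKS}.

\begin{definition}
Let $A$ be suitable and $\nu>\kappa$ regular.
\begin{itemize}
\item $\LCU_k(A,\nu)$ says: there are names $(c_\xi)_{\xi<\nu}$ for elements of $\kappa^\kappa$ such that, for each name $y$, all sufficiently large $\xi<\nu$ satisfy $\Vdash\lnot\,c_\xi\mathrel{R_k}y$.
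\item $\COB_k(A,\nu,\rho)$ says: there are a ${<}\nu$-directed partial order $S$ of size at most $\rho$ and names $(g_s)_{s\in S}$ such that, for each name $f$ for an element of $\kappa^\kappa$, there is $s\in S$ with $\Vdash f\mathrel{R_k}g_t$ for all $t\ge s$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:values}
If $\LCU_k(A,\nu)$ holds, then $A$ forces $\fb(R_k)\le\nu\le\fd(R_k)$. If $\COB_k(A,\nu,\rho)$ holds, then $A$ forces $\fb(R_k)\ge\nu$ and $\fd(R_k)\le\rho$.
\end{lemma}

\begin{proof}
In the first case the $c_\xi$ have no common bound, and for fewer than $\nu$ names $y$ some $c_\xi$ is bounded by none of them. In the second case the $g_s$ include a bound for every $f$, and by directedness a single $g_t$ bounds any fewer than $\nu$ given names.
\end{proof}

\subsection{The large iteration $\PP$: Partial forcings and their copies}\label{ss:P}
A regular cardinal $\nu>\kappa$ is \emph{admissible} if $\rho^\kappa<\nu$ for all $\rho<\nu$.

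\begin{assumption}\label{asm}
$\kappa$ is inaccessible, $2^\rho=\rho^+$ for all $\rho\ge\kappa$, and
\[
\kappa^+=\lambda_0<\lambda_1<\dots<\lambda_N<\lambda,
\]
where $\lambda_1,\dots,\lambda_N,\lambda$ are admissible. We set $\theta=\lambda_n$. Thus $\kappa<\theta=\theta^\kappa<\lambda_{n+1}$.
\end{assumption}

We use iterands of $N+1$ types: Cohen forcing, $n$ localization forcings, Hechler forcing and eventually different forcing.

\begin{definition}
A condition in $Q^k$ is a pair $(s,\Phi)$. The \emph{stem} $s$ is a sequence of length $|s|<\kappa$, and the \emph{side condition} $\Phi$ maps $\kappa$ to $[\kappa]^{<\kappa}$. We require:
\begin{itemize}
\item for $k=0$: $s\in\kappa^{<\kappa}$, and every $\Phi(\beta)$ is empty;
\item for $1\le k\le n$: $s(\beta)$ and $\Phi(\beta)$ are subsets of $\kappa$ of size at most $h_k(\beta)$;
\item for $k=n+1$: $s\in\kappa^{<\kappa}$;
\item for $k=N$: $s\in\kappa^{<\kappa}$, and some cardinal $\rho<\kappa$, called a \emph{width}, bounds all the $|\Phi(\beta)|$.
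\end{itemize}
A sequence $s'$ \emph{obeys} $\Phi$ at $\beta$ if $\Phi(\beta)\subseteq s'(\beta)$ (for $1\le k\le n$), or if $s'(\beta)\notin\Phi(\beta)$ (for the other $k$). We set $(s',\Phi')\le(s,\Phi)$ if $s\subseteq s'$, $s'$ obeys $\Phi$ on $[|s|,|s'|)$, and $\Phi(\beta)\subseteq\Phi'(\beta)$ for all $\beta\ge|s'|$.
\end{definition}

The values of $\Phi$ below $|s|$ play no role. When we take a union of side conditions, we do so pointwise from $|s|$ on, and use $\emptyset$ below $|s|$. Taking unions shows:

\begin{fact}\label{fact:merge}
Any $\tau<\kappa$ conditions of $Q^k$ with the same stem $s$ have a lower bound with stem $s$, provided that $\tau\le h_k(|s|)$ in case $1\le k\le n$.
\end{fact}

Assign to each $\alpha<\lambda$ a \emph{type} $k(\alpha)\le N$ and a set $w_\alpha\subseteq\alpha$ as follows. There are $\lambda$ many steps of type $0$, and they have $w_\alpha=\emptyset$. For $1\le k\le N$, the map $\alpha\mapsto w_\alpha$ is a bijection from the steps of type $k$ onto $[\lambda]^{<\lambda_k}$. This can be arranged because $\lambda$ is regular and $\lambda^{<\lambda_N}=\lambda$.

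\begin{definition}
$\PP=P_\lambda$ is the ${<}\kappa$-support iteration which at step $\alpha$ uses the ${<}\kappa$-support product of $\theta$ copies of $Q_\alpha$, defined below. A pair $x=(\alpha,t)\in\lambda\times\theta$ is a \emph{coordinate} of type $k(\alpha)$, and $\eta_x$ is the union of the stems that the generic filter has at $x$.

For a set $u$ of coordinates, $\BB_u$ is the complete subalgebra of the completion of $\PP$ generated by the truth values of the statements $\eta_x(\beta)=a$ with $x\in u$. A \emph{$u$-name} is a name $z$ for a subset of $V_\kappa$ such that the truth value of each statement $a\in z$ lies in $\BB_u$. (We identify names that are forced to be equal.)

Finally, $Q_\alpha$ is $Q^{k(\alpha)}$ as computed in $V[G\cap\BB_{w_\alpha\times\theta}]$. This is an inner model of the $P_\alpha$-extension.
\end{definition}

A \emph{value} for the coordinate $(\alpha,t)$ is a pair $(s,\Phi)$, where $s\in V$ is a stem and $\Phi$ is a $(w_\alpha\times\theta)$-name forced to be a side condition. In type $N$ we also require $\Phi$ to have a width fixed in $V$.

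A \emph{determined condition} is a function $p$ that assigns values $p(x)=(s_x,\Phi_x)$ to fewer than $\kappa$ coordinates. Every such function is a condition of $\PP$. It has \emph{height} $\gamma$ if all its stems have length $\gamma$. We say that the generic \emph{satisfies} $p$ if, for each $x\in\dom(p)$, the sequence $\eta_x$ extends $s_x$ and obeys $\Phi_x$ on $[|s_x|,\kappa)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item $\PP$ is $\kappa$-strategically closed. Given $\gamma_0<\kappa$ and a set $v$ of fewer than $\kappa$ coordinates, the determined conditions that have a height $\ge\gamma_0$ and whose domain contains $v$ are dense.
\item $\PP$ is $\kappa^+$-cc, and hence suitable.
\item A determined $p$ is in $G$ iff the generic satisfies $p$. Hence $\BB_{\lambda\times\theta}$ is the whole completion of $\PP$.
\item Every $v$-name is a $u$-name for some $u\subseteq v$ of size at most $\kappa$. There are at most $(|v|+\kappa)^\kappa$ many $v$-names.
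\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on the length. As $P_\alpha$ adds no short sequences of ordinals, the model defining $Q_\alpha$ is closed under ${<}\kappa$-sequences in the $P_\alpha$-extension. In $Q_\alpha$, the second player always lengthens the stem beyond the number of the current move. At a limit move $\tau$ the union of the stems then has length at least $\tau$. Since $h_k(\beta)\ge|\tau|$ for $\beta\ge\tau$, the union of the side conditions is again a side condition. Strategic closure passes to products and iterations with ${<}\kappa$-support.

For density, build a decreasing sequence $(p_l)_{l<\omega}$ and increasing ordinals $\gamma_l<\kappa$. Let $p_{l+1}$ decide the set of coordinates used by $p_l$, and a value for $p_l$ at each of them. Let $\gamma_{l+1}$ exceed the lengths of the stems so decided, and make all stems of $p_{l+1}$ longer than $\gamma_{l+1}$. Note that the decisions at step $\alpha$ are made by $p_{l+1}\on\alpha$. Now take at each coordinate the union of the decided stems and of the decided side conditions. The result is a determined condition of height $\sup_l\gamma_l$. By induction on $\alpha$, it is below every $p_l$.

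(b) Among $\kappa^+$ determined conditions, two have the same stems on the intersection of their domains, by the $\Delta$-system lemma. They are compatible by Fact~\ref{fact:merge}.

(c) One direction is clear. Suppose that $r$ forces that the generic satisfies $p$. We may assume that $r$ is determined, that $\dom(r)\supseteq\dom(p)$, and that the stems of $r$ are at least as long as those of $p$. For $x=(\alpha,t)\in\dom(p)$, the stem of $r$ at $x$ extends $s_x$, and $r$ forces that it obeys $\Phi_x$ from $|s_x|$ on. This is a statement about the $P_\alpha$-extension, so $r\on\alpha$ forces it. Adding each $\Phi_x$ to the side condition of $r$ at $x$ therefore gives a common extension of $r$ and $p$. So no such $r$ forces $p\notin G$.

(d) The union of the $\BB_u$ for $u\in[v]^{\le\kappa}$ is closed under complements and under joins of size $\kappa$. By (b) it is closed under all joins, so it equals $\BB_v$. Likewise $|\BB_v|\le(|v|+\kappa)^\kappa$. A $v$-name is given by $\kappa$ many elements of $\BB_v$.
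\end{proof}

From now on all conditions are determined. By (d), there are $\lambda$ many of them. The number of values at a coordinate of type $k$ is
\begin{equation}\label{eq:count}
\text{at most }\theta\text{ if }k\le n,\qquad\text{less than }\lambda_k\text{ if }k>n.
\end{equation}

A \emph{shuffle} is a sequence $\pi=(\pi_\alpha)_{\alpha<\lambda}$ of permutations of $\theta$, acting on coordinates by $\pi(\alpha,t)=(\alpha,\pi_\alpha(t))$. It induces an automorphism of $\PP$ that sends $\eta_x$ to $\eta_{\pi(x)}$. This is seen by induction on $\alpha$: the automorphism of $P_\alpha$ maps $\BB_{w_\alpha\times\theta}$ onto itself, so it preserves $Q_\alpha$, and $\pi_\alpha$ then permutes the factors of the next product. Explicitly,
\[
(\pi p)(\pi(x))=(s_x,\pi\Phi_x).
\]
Thus stems and widths are preserved. For $x=(\alpha,t)$, the name $\pi\Phi_x$ depends only on $\pi\on\alpha$. If $\pi$ fixes $u$ pointwise, then it fixes all $u$-names.

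Because of the copies, a single guardrail will suffice, where~\cite{GKS} uses a family of them. By~\eqref{eq:count} we can fix a value $\ell(x)$ for each coordinate $x$ such that:
\begin{itemize}
\item if $k(\alpha)\le n$, then each value is $\ell(\alpha,t)$ for $\theta$ many $t$;
\item if $k(\alpha)>n$, then each stem is the stem of $\ell(\alpha,t)$ for $\theta$ many $t$.
\end{itemize}
A condition $p$ \emph{follows} $\ell$ if $p(x)=\ell(x)$ for all $x\in\dom(p)$ of type $\le n$, and $p(x)$ has the same stem as $\ell(x)$ for all other $x\in\dom(p)$.

\begin{lemma}\label{lem:move}
Let $u$ be a set of at most $\kappa$ coordinates, and let $p_i$, $i<\kappa$, be conditions. There are shuffles $\pi^i$ fixing $u$ pointwise such that the restrictions of the conditions $\pi^ip_i$ to the complement of $u$ follow $\ell$ and have pairwise disjoint domains.
\end{lemma}

\begin{proof}
We use recursion on $i$, and for fixed $i$ we define $\pi^i_\alpha$ by recursion on $\alpha$. Once $\pi^i\on\alpha$ is known, so is the image of each value $p_i(\alpha,t)$. For each $(\alpha,t)\in\dom(p_i)\setminus u$ choose a different $t'$ such that $\ell(\alpha,t')$ matches this image in the required sense, and such that $(\alpha,t')$ lies neither in $u$ nor in the domain of an earlier $\pi^{i'}p_{i'}$. There are $\theta$ many candidates, and at most $\kappa$ are excluded. Extend $t\mapsto t'$ to a permutation of $\theta$ fixing every $t$ with $(\alpha,t)\in u$.
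\end{proof}

\subsection{A normal ultrafilter}\label{ss:D}
For the rest of this section we assume, in addition to Assumption~\ref{asm}:

\begin{assumption}\label{asm:laver}
$V=V_0[H]$, where $\kappa$ is supercompact in $V_0$ and $H$ is generic for the Laver preparation $L$ for strategically closed forcings.
\end{assumption}

That is, $L$ is the Easton iteration of length $\kappa$ which, at an inaccessible closure point $\alpha$ of a Laver function, uses the guessed forcing if it is $\alpha$-strategically closed. It has size $\kappa$. We use its standard property (\cite{Lav}; for the closure computations see~\cite{Cu}):
\begin{quote}
Let $\dot P$ be an $L$-name for a $\kappa$-strategically closed forcing, and let $\Lambda$ be a large enough cardinal. Then there is an elementary $j:V_0\to M$ with critical point $\kappa$, $j(\kappa)>\Lambda$ and ${}^\Lambda M\subseteq M$, such that $j(L)=L*\dot P*\dot T$ and $\dot T$ is forced to be $(\Lambda+1)$-strategically closed.
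\end{quote}

\begin{lemma}\label{lem:D}
$\PP$ forces that there is a normal ultrafilter $D$ on $\kappa$ with the following properties, for all sequences in $V$.
\begin{enumerate}[(D1)]
\item If $r_i$, $i<\kappa$, follow $\ell$ and have pairwise disjoint domains, then $\{i:r_i\in G\}\in D$.
\item If $x$ has type $N$, and $\Phi_i$, $i<\kappa$, are side conditions of values for $x$ with a common width, then $\{i:(\forall\beta\ge i)\ \eta_x(\beta)\notin\Phi_i(\beta)\}\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be $\PP$-generic over $V$. Take $j$ as above for $\PP$ and some large $\Lambda\ge\lambda$. Let $K$ be $T$-generic over $V[G]$, and set $M'=M[H][G][K]$. Then $j$ lifts to $j:V\to M'$, and $M'$ is closed under $\Lambda$-sequences in $V[G][K]$.

For a sequence $\bar a=(a_i)_{i<\kappa}$ in $V$, write $a^*=j(\bar a)(\kappa)$. There are at most $\lambda$ many sequences as in (D1) or (D2). So the following definition of a condition $m\in j(\PP)$ can be carried out in $M'$.

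\emph{At a coordinate $j(x)$.} The stem is $\eta_x$, which has length $\kappa$. The side condition is the union of all $j(\Phi)$, where $\Phi$ is a side condition at $x$ of a condition in $G$, and, if $x$ has type $N$, of all $\Phi^*$, where $\bar\Phi$ is as in (D2).

This is a value. For types $n+1$ and $N$, we have united at most $\lambda<j(\kappa)$ side conditions. For a type $1\le k\le n$, note that $G$ adds $\lambda$ many subsets of $\kappa$. Hence in $M'$ we have $j(h_k)(\kappa)\ge2^\kappa\ge|\lambda|$, and Fact~\ref{fact:merge} applies.

\emph{At a coordinate $z\in\dom(r^*)$, for some $\bar r$ as in (D1).} Each $x$ belongs to $\dom(r_i)$ for at most one $i<\kappa$. By elementarity, $z$ is not of the form $j(x)$. Also, every $r^*$ follows $j(\ell)$. If $z$ has type $\le n$, set $m(z)=j(\ell)(z)$. Otherwise all the $r^*(z)$ have the same stem, and we take this stem together with the union of their side conditions.

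The domain of $m$ has size less than $j(\kappa)$, and clearly $m\le r^*$ for every $\bar r$ as in (D1).

We claim that $m\le j(p)$ for all $p\in G$. We prove $m\on j(\alpha)\le j(p\on\alpha)$ by induction on $\alpha$, simultaneously for all such $p$. The domain of $j(p)$ is $j''\dom(p)$. Let $x=(\alpha,t)$ and $p(x)=(s,\Phi)$. Then $j(p)(j(x))=(s,j(\Phi))$ and $s\subseteq\eta_x$. It remains to see that $m\on j(\alpha)$ forces $\eta_x$ to obey $j(\Phi)$ at each $\beta\in[|s|,\kappa)$. Some $p'\in G\cap P_\alpha$ decides $\Phi(\beta)$ to be a set $a\in V_\kappa$. Then $j(p')$ forces $j(\Phi)(\beta)=a$, and $m\on j(\alpha)\le j(p')$ by induction. Since $p\in G$, the sequence $\eta_x$ obeys this set at $\beta$. This proves the claim.

Let $G'\ni m$ be $j(\PP)$-generic over $V[G][K]$. Lift $j$ to $V[G]\to M'[G']$, and set
\[
D=\{X\in\mathcal P(\kappa)\cap V[G]:\kappa\in j(X)\}.
\]
In $V[G]$ we have $2^\kappa\le\lambda$, and the forcing $T*j(\PP)$ is $(\Lambda+1)$-strategically closed. So $D\in V[G]$, and there it is a normal ultrafilter. Property (D1) holds since $r^*\in G'$. Property (D2) holds since $m$ forces that the generic at $j(x)$ obeys $\Phi^*$ from $\kappa$ on.
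\end{proof}

Fix a name $\dot D$ for such an ultrafilter. Let $\bar\Phi=(\Phi_i)_{i<\kappa}$ be names for side conditions of type $N$ with a common width $\rho$. Define the name $\lim\bar\Phi$ by
\[
\zeta\in(\lim\bar\Phi)(\beta)\iff\{i:\zeta\in\Phi_i(\beta)\}\in\dot D .
\]
By $\kappa$-completeness, it has width $\rho$ as well. Call $w\subseteq\lambda$ \emph{closed} if $\lim\bar\Phi$ is a $(w\times\theta)$-name whenever all the $\Phi_i$ are.

\begin{lemma}\label{lem:closed}
Every $w\in[\lambda]^{<\lambda_N}$ is contained in a closed set of size less than $\lambda_N$.
\end{lemma}

\begin{proof}
There are fewer than $\lambda_N$ sequences of $(w\times\theta)$-names of length $\kappa$. By Lemma~\ref{lem:basic}(c,d), each limit depends on at most $\kappa$ steps. Add all these steps to $w$, and repeat this $\kappa^+$ times. By Lemma~\ref{lem:basic}(d), each sequence of names over the union occurs at some stage. So the union is closed.
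\end{proof}

\begin{lemma}\label{lem:limit}
Let $p_i$, $i<\kappa$, be conditions whose domains contain $\nabla$. Assume:
\begin{itemize}
\item the restrictions $r_i$ of the $p_i$ to the complement of $\nabla$ follow $\ell$ and have pairwise disjoint domains;
\item at each $x\in\nabla$ of type less than $N$, all $p_i(x)$ are equal;
\item at each $x=(\alpha,t)\in\nabla$ of type $N$, the values $p_i(x)=(s_x,\Phi_{x,i})$ have the same stem and width, and $w_\alpha$ is closed.
\end{itemize}
Then some condition forces $\{i:p_i\in G\}\in\dot D$.
\end{lemma}

\begin{proof}
Define $q$ with domain $\nabla$. At a coordinate of type less than $N$, use the common value. At $x$ of type $N$, use $(s_x,\lim(\Phi_{x,i})_{i<\kappa})$. This is a value, because $w_\alpha$ is closed.

Assume $q\in G$, and let $x\in\nabla$ have type $N$. For each $\beta\ge|s_x|$, the ordinal $\eta_x(\beta)$ is not in the limit at $\beta$. So $\{i:\eta_x(\beta)\notin\Phi_{x,i}(\beta)\}\in D$. By normality, $\eta_x$ obeys $\Phi_{x,i}$ on $[|s_x|,i)$ for $D$-many $i$. By (D2), it obeys $\Phi_{x,i}$ on $[i,\kappa)$ for $D$-many $i$. By (D1), $r_i\in G$ for $D$-many $i$. As $|\nabla|<\kappa$, the generic satisfies $p_i$ for $D$-many $i$. Now apply Lemma~\ref{lem:basic}(c).
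\end{proof}

\subsection{The subalgebra $\BB$ and the $\COB$ property}

\begin{definition}
The set $\Gamma\subseteq\lambda$ of \emph{good} steps is defined by recursion.
\begin{itemize}
\item Every step of type $0$ is good.
\item A step $\alpha$ of type $1,\dots,n+1$ is good if $w_\alpha\subseteq\Gamma$.
\item A step $\alpha$ of type $N$ is good if $w_\alpha$ is closed.
\end{itemize}
The \emph{initial forcing} is $\BB=\BB_{\Gamma\times\theta}$.
\end{definition}

For a good step of type $N$, the set $w_\alpha$ may well contain bad steps.

As a complete subalgebra of the completion of $\PP$, the forcing $\BB$ is suitable. It forces $2^\kappa=\lambda$, by Lemma~\ref{lem:basic}(d) and since it contains $\lambda$ many Cohen steps. The relations $R_k$ are absolute. So for $\BB$-names it does not matter whether we force with $\BB$ or with $\PP$.

\begin{lemma}\label{lem:cob}
$\COB_k(\BB,\lambda_k,\lambda)$ holds for $1\le k\le N$.
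\end{lemma}

\begin{proof}
Let $S$ be the set of good steps of type $k$, ordered by inclusion of the sets $w_\alpha$, and let $g_\alpha=\eta_{(\alpha,0)}$. For $k<N$ the order $S$ is isomorphic to $[\Gamma]^{<\lambda_k}$. For $k=N$ it is isomorphic to a cofinal subset of $[\lambda]^{<\lambda_N}$, by Lemma~\ref{lem:closed}. In both cases it is ${<}\lambda_k$-directed.

A $\BB$-name $f$ for an element of $\kappa^\kappa$ is a $(w\times\theta)$-name for some $w\subseteq\Gamma$ of size at most $\kappa$. Some $\alpha\in S$ has $w_\alpha\supseteq w$. For every $\alpha'$ above $\alpha$ in $S$, the function $f$ lies in the model defining $Q_{\alpha'}$. So it is dense in $Q_{\alpha'}$ to add $\beta\mapsto\{f(\beta)\}$ to the side condition, or $\beta\mapsto[0,f(\beta)]$ if $k=n+1$. Hence $\Vdash f\mathrel{R_k}g_{\alpha'}$.
\end{proof}

\subsection{The $\LCU$ property}
Let $(\alpha_\xi)_{\xi<\lambda}$ enumerate the steps of type $0$. Set $x_\xi=(\alpha_\xi,0)$ and $c_\xi=\eta_{x_\xi}$.

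\begin{lemma}\label{lem:lcu}
Let $k\le N$, and let $\nu\in[\lambda_k,\lambda]$ be admissible; for $k=0$ we also allow $\nu=\kappa^+$. Then $(c_\xi)_{\xi<\nu}$ witnesses $\LCU_k(\BB,\nu)$.
\end{lemma}

\begin{proof}
Suppose that this fails for the $\BB$-name $y$. We may assume that $y$ is forced to be a $k$-slalom if $k\le n$, and an element of $\kappa^\kappa$ otherwise. For $\nu$ many $\xi$ there is $p_\xi\in\PP$ forcing $c_\xi\mathrel{R_k}y$. By Lemma~\ref{lem:basic}(a) and thinning out, we may assume that there is $\gamma<\kappa$ such that each $p_\xi$ has height $\gamma$, has $x_\xi$ in its domain, and forces that the relation between $c_\xi(\beta)$ and $y(\beta)$ holds for all $\beta\ge\gamma$.

We next arrange that at each coordinate of type at most $k$, fewer than $\nu$ values occur among the $p_\xi$. For $k>n$ this is true by~\eqref{eq:count}, and for $k=0$ there are only $\kappa$ values. Assume $1\le k\le n$. Choose $Z\subseteq\theta$ of size $\kappa$ such that $0\in Z$ and $y$ is a $(\lambda\times Z)$-name. Choose $Z'\supseteq Z$ with $|Z'\setminus Z|=\kappa$. The domain and the side conditions of $p_\xi$ involve at most $\kappa$ coordinates. Apply to $p_\xi$ a shuffle that fixes $\lambda\times Z$ pointwise and moves these coordinates into $\lambda\times Z'$. This changes neither $y$ nor $c_\xi$. Afterwards, the side conditions at step $\alpha$ are $(w_\alpha\times Z')$-names, and for $k(\alpha)\le k$ there are fewer than $\lambda_k$ of those.

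By the $\Delta$-system lemma and the assumption on $\nu$, we may thin out again, keeping $\nu$ many $\xi$, so that:
\begin{itemize}
\item the domains form a $\Delta$-system with root $\nabla$, and $x_\xi\notin\nabla$;
\item at each $x\in\nabla$ the stems agree, and in type $N$ so do the widths;
\item at each $x\in\nabla$ of type at most $k$ the values agree.
\end{itemize}
For $a<\kappa$, let $p^a_\xi$ be $p_\xi$ with the stem at $x_\xi$ extended by $a$. It forces $c_\xi(\gamma)=a$.

\emph{Case $k\le n$.} Set $\tau=h_k(\gamma)^+<\kappa$, and choose distinct $\xi_i$ for $i<\tau$. The conditions $p^i_{\xi_i}$ have a common lower bound. Indeed, they agree at the root coordinates of type at most $k$. At the other root coordinates Fact~\ref{fact:merge} applies, as $h_{k'}(\gamma)\ge\tau$ for $k'>k$. The lower bound forces $\tau\subseteq y(\gamma)$, whereas $|y(\gamma)|\le h_k(\gamma)$.

\emph{Case $k=N$.} All $p_\xi$ have the same restriction to $\nabla$. Extend it to some $q$ that decides $y(\gamma)=a$. Choose $\xi$ with $\dom(p_\xi)\cap\dom(q)=\nabla$. Then $q$ and $p^a_\xi$ are compatible, and a common extension forces $c_\xi(\gamma)=y(\gamma)$. This contradicts the choice of $p_\xi$.

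\emph{Case $k=n+1$.} Let $\nabla'=\nabla\cap(\Gamma\times\theta)$ be the good part of the root. The name $y$ is a $(\Gamma\times\theta)$-name. By the definition of $\Gamma$, so is the common side condition at each $x\in\nabla'$ of type less than $N$. Choose $u\subseteq\Gamma\times\theta$ of size at most $\kappa$ such that $\nabla'\subseteq u$ and all these names are $u$-names. As $\nu>\kappa$, there are distinct $\xi_i$, $i<\kappa$, with $\dom(p_{\xi_i})\cap u=\nabla'$.

Apply Lemma~\ref{lem:move} to $u$ and the conditions $p^i_{\xi_i}$, and set $q_i=\pi^ip^i_{\xi_i}$. The condition $p^i_{\xi_i}$ forces $y(\gamma)\ge i$, and $\pi^i$ fixes $y$. Hence
\[
q_i\Vdash y(\gamma)\ge i .
\]
We have $\dom(q_i)\cap u=\nabla'$. Outside $\nabla'$, the $q_i$ follow $\ell$ and have pairwise disjoint domains. At the coordinates in $\nabla'$ of type less than $N$, the shuffles have not changed the values. At those of type $N$, they have preserved stems and widths, and the sets $w_\alpha$ are closed because these steps are good.

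So Lemma~\ref{lem:limit} applies, with root $\nabla'$. It gives a condition forcing $y(\gamma)\ge i$ for unboundedly many $i<\kappa$, which is impossible.
\end{proof}

Together with Lemma~\ref{lem:values} and Fact~\ref{fact:char}, we have shown:

\begin{theorem}\label{thm:initial}
Under Assumptions~\ref{asm} and~\ref{asm:laver}, the suitable forcing $\BB$ satisfies:
\begin{itemize}
\item $\LCU_k(\BB,\nu)$, for $k\le N$ and $\nu\in[\lambda_k,\lambda]$ either admissible or equal to $\lambda_k$;
\item $\COB_k(\BB,\lambda_k,\lambda)$, for $1\le k\le N$.
\end{itemize}
In particular, $\BB$ forces $\bl k=\lambda_k$ for $k\le n$, and
\[
\fb_\kappa=\lambda_{n+1}<\non(\Mk)=\lambda_N<\cov(\Mk)=2^\kappa=\lambda.
\]
\end{theorem}

\begin{remark}
For $k\le n$, the proofs of Lemmas~\ref{lem:cob} and~\ref{lem:lcu} do not use $\dot D$, and they work with $\Gamma$ replaced by $\lambda$. So under Assumption~\ref{asm} alone, $\PP$ forces $\bl k=\lambda_k$ for all $k\le n$.
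\end{remark}

\section{Boolean ultrapowers}\label{sec:bup}

The following embeddings are constructed in~\cite[Sections 2.1 and 2.2]{GKS}.

\begin{fact}\label{fact:bup}
Let $\sigma$ be strongly compact, and let $\tau>\sigma$ be regular with $\tau^\sigma=\tau$. Then there is an elementary $j:V\to M$ with critical point $\sigma$ such that:
\begin{itemize}
\item $M$ is transitive and closed under ${<}\sigma$-sequences;
\item $\cf(j(\sigma))=\tau$, and $|j(\rho)|=\tau$ whenever $\sigma\le\rho\le\tau$;
\item $j''S$ is cofinal in $j(S)$ for every ${\le}\sigma$-directed partial order $S$.
\end{itemize}
\end{fact}

We call such a $j$ a \emph{BUP-embedding from $\sigma$ to $\tau$}. Note that $\cf(j(\nu))=\nu$ for all regular $\nu\neq\sigma$. The next lemma is the version at $\kappa$ of~\cite[Sections 2.3 and 2.4]{GKS}, and the argument is the same.

\begin{lemma}\label{lem:bup}
Let $j$ be a BUP-embedding from $\sigma>\kappa^+$ to $\tau$, let $A$ be suitable, and let $\sigma\le\rho\le\tau$. Then $j(A)$ is suitable, as a forcing over $V$. Moreover:
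\begin{enumerate}[(a)]
\item If $A$ forces $2^\kappa=\rho$, then $j(A)$ forces $2^\kappa=\tau$.
\item $\LCU_k(A,\nu)$ implies $\LCU_k(j(A),\nu)$ if $\nu\ne\sigma$, and $\LCU_k(j(A),\tau)$ if $\nu=\sigma$.
\item $\COB_k(A,\nu,\rho)$ implies $\COB_k(j(A),\nu,\tau)$ if $\nu<\sigma$, and $\COB_k(j(A),\nu,\rho)$ if $\nu>\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The model $M$ contains all its subsets of size $\kappa^+$, and it believes that $j(A)$ is suitable. So $j(A)$ is $\kappa^+$-cc in $V$. Any fewer than $\kappa$ maximal antichains form a sequence in $M$, and therefore have a common refinement. Thus $j(A)$ is suitable.

A $j(A)$-name for a subset of $V_\kappa$ is given by $\kappa$ many antichains, so we may assume that it lies in $M$. A filter $G$ that is generic over $V$ is generic over $M$, and $M[G]$ and $V[G]$ have the same subsets of $V_\kappa$. This gives (a), as $M[G]\models2^\kappa=j(\rho)$. Since $j$ fixes $\kappa$ and the $h_m$, it also shows that whatever $M$ believes to be forced about an instance of $R_k$ is forced over $V$.

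(b) If $\bar c$ is a witness for $A$, then $j(\bar c)$ has the defining property in $M$, with length $j(\nu)$. By the above it has this property in $V$. Pass to a cofinal subsequence of length $\cf(j(\nu))$.

(c) If $(S,\bar g)$ is a witness for $A$, then in the same way each name $f$ is bounded by $j(\bar g)$ on a cone of $j(S)$. If $\nu<\sigma$, then $j(S)$ is ${<}\nu$-directed in $M$ and hence in $V$, and it has size at most $|j(\rho)|=\tau$. If $\nu>\sigma$, use the cofinal subset $j''S$, which is isomorphic to $S$.
\end{proof}

\section{Composing the embeddings}\label{sec:main}

\begin{theorem}
Let $n\ge1$ and $N=n+2$. Assume that $\kappa$ is supercompact and that $2^\rho=\rho^+$ for all $\rho\ge\kappa$. Let
\[
\kappa^+=\lambda_0<\sigma_0<\lambda_1<\sigma_1<\dots<\sigma_{N-1}<\lambda_N<\mu_N<\mu_{N-1}<\dots<\mu_0
\]
be regular cardinals. Assume that each $\sigma_i$ is strongly compact, and that none of $\lambda_1,\dots,\lambda_N,\mu_N$ is the successor of a cardinal of cofinality at most $\kappa$.

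Then there is a forcing extension, preserving all cardinals $\ge\kappa$, in which $\kappa$ is inaccessible and
\begin{gather*}
\bl k=\lambda_k\quad\text{and}\quad\dl k=\mu_k\quad\text{for }k\le n,\\
\add(\Mk)=\fb_\kappa=\lambda_{n+1},\qquad\non(\Mk)=\lambda_N,\\
\cov(\Mk)=\mu_N,\qquad\fd_\kappa=\cof(\Mk)=\mu_{n+1},\qquad2^\kappa=\mu_0.
\end{gather*}
\end{theorem}

The hypothesis is consistent relative to $N+1$ supercompact cardinals, since GCH can be forced while preserving supercompactness~\cite{Me}.

\begin{proof}
First force with $L$, and call the result $V$. As $|L|=\kappa$, the cardinal arithmetic from $\kappa$ on is unchanged, and the $\sigma_i$ remain strongly compact~\cite{LS}. So Assumptions~\ref{asm} and~\ref{asm:laver} hold with $\lambda=\mu_N$.

For $i<N$, let $j_i$ be a BUP-embedding of $V$ from $\sigma_i$ to $\mu_i$. Let $A_N$ be the forcing $\BB$ of Theorem~\ref{thm:initial}, and set $A_i=j_i(A_{i+1})$ for $i=N-1,\dots,0$. Every $A_i$ is suitable. We compute the values forced by $A_0$.

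\emph{Claim:} $A_0$ forces $2^\kappa=\mu_0$.

\emph{Proof:} By Lemma~\ref{lem:bup}(a) and downward induction, $A_i$ forces $2^\kappa=\mu_i$.

\emph{Claim:} $\LCU_k(A_0,\lambda_k)$ holds for all $k\le N$, and so does $\LCU_N(A_0,\mu_N)$.

\emph{Proof:} These statements hold for $A_N$, and none of the cardinals involved is a critical point. Apply Lemma~\ref{lem:bup}(b).

\emph{Claim:} $\LCU_k(A_0,\mu_k)$ holds for $k<N$.

\emph{Proof:} The cardinal $\sigma_k$ is admissible and lies in $[\lambda_k,\lambda]$, so $\LCU_k(A_N,\sigma_k)$ holds. The embeddings $j_i$ with $i>k$ preserve this. Then $j_k$ turns it into $\LCU_k(A_k,\mu_k)$, which the remaining embeddings preserve.

\emph{Claim:} $\COB_k(A_0,\lambda_k,\mu_k)$ holds for $1\le k\le N$.

\emph{Proof:} We start with $\COB_k(A_N,\lambda_k,\mu_N)$. For $k\le i<N$ we have $\sigma_i>\lambda_k$, so Lemma~\ref{lem:bup}(c) gives $\COB_k(A_i,\lambda_k,\mu_i)$. For $i<k$ we have $\sigma_i<\lambda_k$, so the parameters no longer change.

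By Lemma~\ref{lem:values}, $A_0$ forces $\fb(R_k)=\lambda_k$ and $\fd(R_k)=\mu_k$ for $1\le k\le N$. For $k=0$ the same follows from the first three claims and the trivial bounds $\fb(R_0)\ge\kappa^+$ and $\fd(R_0)\le2^\kappa$. Fact~\ref{fact:char} now gives the theorem.
\end{proof}

\section{Questions}\label{sec:q}

\begin{enumerate}[(a)]
\item Is $\fb_\kappa<\non(\Mk)$ consistent with $\kappa$ supercompact?

The cardinal $\kappa$ is measurable after forcing with $\PP$, but the definition of $\BB$ discards steps on which the ultrafilter depends. We do not know whether $\kappa$ is measurable after forcing with $\BB$.

\item How much large cardinal strength is needed?

On $\omega$, the Boolean ultrapowers were later replaced by intersections with elementary submodels~\cite{GKMS}. It is natural to try to remove the cardinals $\sigma_i$ in the same way. That would not affect our use of the supercompactness of $\kappa$.

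\item Are $\add(\Mk)<\fb_\kappa$ and $\fd_\kappa<\cof(\Mk)$ consistent for inaccessible $\kappa$?

These are also asked in~\cite{BBFM}. Each implies $\cov(\Mk)<\non(\Mk)$, whereas all our models have $\non(\Mk)<\cov(\Mk)$.

\item Can further characteristics at $\kappa$ be given separate values as well?

Candidates are the partial localization cardinals of~\cite{BBFM} and the characteristics of the higher null ideal~\cite{BGS}.
\end{enumerate}

\end{document}
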